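\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Energy decay for degenerately damped waves in flat geometry}
\author{Claude}
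\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal polynomial decay exponent of the damped wave equation on the flat torus $\T^n$ for every smooth damping, and more generally for every measurable damping comparable to $|F|^{2\gamma}$ with $F$ smooth. The exponent is $1+\frac1{m\gamma}$, where $m$ is the largest order to which $F$ vanishes along a whole geodesic. It is attained when $F$ is analytic or $m=1$. The results extend to compact manifolds modelled on such a torus near their undamped geodesics. The case $m=1$ contains a theorem of L\'eautaud and Lerner. The case $m=\infty$ shows that every nonzero smooth damping on $\T^n$ gives decay at rate $t^{-1+\eps}$, which answers a question of Anantharaman and L\'eautaud. The proof estimates each wave packet at the scale where it starts to feel the damping, and then sums over the scales.
\end{abstract}

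\section{Introduction and main results}
\subsection{Introduction}
Let $(M,g)$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $n\ge2$, and let $0\le b\in L^\infty(M)$. The solutions of
\begin{equation}\label{wave}
\partial_t^2u-\Delta_gu+b\,\partial_tu=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{equation}
have nonincreasing energy $E(u(t))=\frac12(\|\nabla u(t)\|^2+\|\partial_tu(t)\|^2)$. Norms without a subscript are $L^2$ norms. Let $\omega_b$ be the union of the open sets on which $b$ has a positive essential infimum. We always suppose $\omega_b\ne\emptyset$, and we call a geodesic \emph{undamped} if it never meets $\omega_b$. When no geodesic is undamped, the Geometric Control Condition holds and the energy decays exponentially \cite{RT}. Otherwise one measures decay on smoother data, following Lebeau \cite{Le}.

\begin{definition}
We say that \eqref{wave} \emph{decays at rate} $\rho(t)$ if there is $C$ such that
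$E(u(t))^{1/2}\le C\rho(t)(\|u_0\|_{H^2}+\|u_1\|_{H^1})$ for all $t\ge1$ and all $(u_0,u_1)\in H^2\times H^1$.
\end{definition}

Our main object is the flat torus $\T^n=(\R/2\pi\Z)^n$, with a damping such that
\begin{equation}\label{H}
C_1^{-1}|F|^{2\gamma}\le b\le C_1|F|^{2\gamma}\ \text{ a.e.},\qquad
F\in C^\infty(\T^n;\R^d),\quad F\not\equiv0,\quad \gamma>0 .
\end{equation}
Every nonzero smooth $b\ge0$ is of this form, with $F=b$ and $\gamma=\frac12$. Let $\ord_xF$ be the smallest $|\alpha|$ such that $\partial^\alpha F(x)\ne0$, or $\infty$ if there is none. We set
\begin{equation}\label{m}
m=m(F)=\sup_{\Gamma}\ \inf_{x\in\Gamma}\ \ord_xF\ \in\{0,1,2,\dots,\infty\},
\end{equation}
where $\Gamma$ runs over the complete geodesics of $\T^n$. The value $m=0$ corresponds to geometric control. Three examples illustrate the other values.

\begin{example}\label{ex1}
Let $b$ be comparable to $\dist(x,\Sigma)^{2\gamma}$, where $\Sigma\subset\T^n$ is any compact smooth submanifold of positive codimension containing a geodesic. Patching local defining functions gives \eqref{H} with $m=1$.
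\end{example}
\begin{example}\label{ex2}
On $\T^3$, let $b=F^2$ with $F=\sin^2x_1-\sin^3x_2$. The zero set is a union of undamped geodesics and has cuspidal edges. Here $\gamma=1$ and $m=2$.
\end{example}
\begin{example}\label{ex3}
Let $b$ be smooth, equal to $e^{-1/x_1}\sin^2(1/x_1)$ for small $x_1>0$ and to $0$ for small $x_1\le0$. Then $m=\infty$.
\end{example}

L\'eautaud and Lerner \cite{LL} proved decay at the sharp rate $t^{-1-1/\gamma}$ on products $M'\times\T^{n''}$. In their setting the undamped geodesics fill a torus $\{y'\}\times\T^{n''}$, the metric is flat near it, and $b=b(x')$ is comparable to $|x'-y'|^{2\gamma}$ there. Burq and Zuily \cite{BZ1} removed the invariance of $b$ and allowed any metric that is a product near the undamped set. For an arbitrary submanifold of an arbitrary manifold they obtained the slower rate $t^{-1/\gamma}$ \cite{BZ2}. Kleinhenz \cite{K3} treated non-polynomial radial profiles in the product setting, as well as crossing geodesics on $\T^2$. These results give no sharp rate in Example \ref{ex1} in general, or in Example \ref{ex2}.

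At the other extreme, suppose that $b$ vanishes near a geodesic of the torus. Anantharaman and L\'eautaud \cite{AL} showed that the rate $t^{-1/2}$ holds and that no rate faster than $t^{-1}$ does. On $\T^2$ they came close to $t^{-1}$ for regular $b$ satisfying $|\nabla b|\le Cb^{1-\eps}$, extending work of Burq and Hitrik \cite{BH}. Refinements on $\T^2$ are in \cite{Su,DKP,K3}. The paper \cite{AL} asks whether such a result holds for $n\ge3$, and it singles out the vanishing profile of Example \ref{ex3} as an open case. For that example on $\T^2$, with $b=b(x_1)$, the best rate known to us is $t^{-4/5+\eps}$ \cite{K2}.

All these decay statements are equivalent to estimates for
\[
P_\lambda=-\Delta_g-\lambda^2+i\lambda b,\qquad D(P_\lambda)=H^2(M).
\]
\begin{proposition}[\cite{BT}, {\cite[Proposition 2.4]{AL}}]\label{BT}
Let $\alpha>0$. Equation \eqref{wave} decays at rate $t^{-1/\alpha}$ if and only if there are $C,\lambda_0$ such that
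\begin{equation}\label{res}
\lambda^{1-\alpha}\|u\|\le C\|P_\lambda u\|\qquad\text{for all }u\in H^2(M),\ \lambda\ge\lambda_0 .
\end{equation}
\end{proposition}

\subsection{Main results}
We begin with the obstruction, which comes from the quasimodes of \cite{LL}.

\begin{theorem}\label{lower}
Assume \eqref{H}, and let $\ell$ be an integer with $1\le\ell\le m$. There are $\lambda_j\to\infty$ and $u_j\in H^2(\T^n)$ with $\|u_j\|=1$ and
$\|P_{\lambda_j}u_j\|\le C\lambda_j^{1/(\ell\gamma+1)}$.
Equation \eqref{wave} does not decay at any rate $o(t^{-1-\frac1{\ell\gamma}})$.
\end{theorem}

The converse is easiest under a Lipschitz condition, so we state that case first.

\begin{theorem}\label{lip}
Assume \eqref{H} with $1\le m<\infty$, and suppose that $|F|^{1/m}$ is Lipschitz. Then \eqref{wave} decays at rate $t^{-1-\frac1{m\gamma}}$.
\end{theorem}

The condition is automatic when $m=1$, so Example \ref{ex1} decays at the sharp rate $t^{-1-1/\gamma}$. It is also automatic when $m=2$ and $F\geq 0$ is scalar, because then $|\nabla F|^2\le CF$. Our main theorem requires nothing beyond \eqref{H}. We use the convention $1/\infty=0$.

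\begin{theorem}\label{main}
Assume \eqref{H} with $1\le m\le\infty$.
\begin{enumerate}
\item[(i)] For every $\eps>0$, equation \eqref{wave} decays at rate $t^{-1-\frac1{m\gamma}+\eps}$.
\item[(ii)] If $F$ is real-analytic, then $m<\infty$ and \eqref{wave} decays at rate $t^{-1-\frac1{m\gamma}}$.
\end{enumerate}
\end{theorem}

The sharp rate in Example \ref{ex2} is therefore $t^{-3/2}$. Taking $F=b$ in the three theorems gives a classification of smooth dampings.

\begin{corollary}\label{cor}
Let $b\ge0$ be smooth on $\T^n$, not identically zero, and with at least one undamped geodesic. Then
\[
\sup\{\beta:\ \eqref{wave}\text{ decays at rate }t^{-\beta}\}=1+\frac2{m(b)} .
\]
The supremum is attained if $b$ is analytic or $m(b)=2$. In all cases, \eqref{wave} decays at rate $t^{-1+\eps}$ for every $\eps>0$.
\end{corollary}

This answers both questions of \cite{AL} mentioned above. No finite order of differentiability can replace smoothness: for $b=(|x_1|-a)_+^\beta$ the sharp rate is $t^{-(\beta+2)/(\beta+3)}$ \cite{K1,DK}.

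The last result shows that the global geometry plays no role.

\begin{theorem}\label{local}
Let $(M,g,b)$ and $(M',g',b')$ be as in \eqref{wave}, and let $Z$, $Z'$ be the unions of their undamped geodesics. Suppose that an isometry maps a neighbourhood of $Z$ onto a neighbourhood of $Z'$, and that $b$ and $b'$ are comparable under this identification. Then, for $0<\alpha\le2$, estimate \eqref{res} holds on $M$ if and only if it holds on $M'$.
\end{theorem}

Theorems \ref{lip} and \ref{main} thus hold on every manifold that agrees with a model \eqref{H} near its undamped geodesics. The main theorem of \cite{LL} is the case $F=(\sin x_j,\,1-\cos x_j)_{j\le n-n''}$, for which $m=1$.

\begin{remark}
We do not know whether the $\eps$ in Theorem \ref{main}(i) can be removed for every smooth $F$ with $2\le m<\infty$; see Section \ref{s:comments}. The curved products of \cite{BZ1} are also outside our framework.
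\end{remark}

The paper is organized as follows. Section \ref{s:Rn} proves the basic estimate on $\R^n$. Section \ref{s:lemmata} contains a scaling lemma and a recurrence lemma for the damping, and Section \ref{s:packets} applies the basic estimate to wave packets on the torus. Theorems \ref{lip}, \ref{main}, \ref{local} and \ref{lower} are proved in Sections \ref{s:lip} to \ref{s:lower}, in this order. Section \ref{s:comments} discusses the method and its sources. An appendix recalls the function spaces used.

\section{An estimate for the Schr\"odinger group on $\R^n$}\label{s:Rn}
\subsection{Statement}
Let $\phi(y)=\pi^{-n/4}e^{-|y|^2/2}$. We write $\cH^s$ for the Shubin--Sobolev space on $\R^n$ and $\|\cdot\|_s$ for its norm (see the appendix). The following proposition says that the Gaussian can be observed, up to a small error in a weak norm, at a bounded number of times and away from any given algebraic sets.

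\begin{proposition}\label{key}
Let $N,K\ge1$ be integers and let $\cP$ be a compact set of nonzero polynomial maps $\R^n\to\R^{d+1}$ of degree at most $N$. There is an integer $B=B(n,N,K)$ such that, for all $\eta,\delta>0$, there are $c_0>0$ and a finite set $\Psi\subset C_c^\infty(\R^n)$ with the following property.

Given $p_1,\dots,p_B\in\cP$ and $t_1,\dots,t_B\in[-1,1]$ at mutual distances at least $\delta$, one can choose $\psi_1,\dots,\psi_B\in\Psi$ such that $|p_j|\ge c_0$ on $\supp\psi_j$ and
\begin{equation}\label{keyest}
|\la v,\phi\ra|\le\eta\|v\|_{-K}+\sum_{j=1}^B|\la e^{it_j\Delta}v,\psi_j\ra|\qquad\text{for all }v\in\cH^{-K}.
\end{equation}
\end{proposition}

\subsection{A uniqueness lemma}
Let $N_1=N(K+1)$, let $N_2$ be the dimension of the space of complex polynomials of degree at most $N_1$ on $\R^n$, and set $B=N_1N_2+1$.

\begin{lemma}\label{uniq}
Let $v\in\cH^{-K}$. Suppose that, for $B$ distinct times $t_j$, the distribution $e^{it_j\Delta}v$ is supported in the zero set of a nonzero polynomial $q_j$ of degree at most $N$. Then $v=0$.
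\end{lemma}
\begin{proof}
The distribution $e^{it_j\Delta}v$ has order at most $K$, and $q_j^{K+1}$ vanishes on its support together with all derivatives of order at most $K$. Hence $q_j^{K+1}e^{it_j\Delta}v=0$ \cite[Theorem 2.3.3]{Ho}.

For polynomials $q$ of degree at most $N_1$, consider the linear map
\[
\mathcal L(t)q=e^{-it\Delta}\big(q\,e^{it\Delta}v\big)=q(y+2tD)v,\qquad D=-i\nabla .
\]
It takes values in the finite-dimensional span of the $y^\alpha D^\beta v$ with $|\alpha|+|\beta|\le N_1$. In fixed bases, its entries are polynomials in $t$ of degree at most $N_1$. Its minors of size $N_2$ have degree less than $B$. They vanish at $t_1,\dots,t_B$, where $\mathcal L$ is not injective, so they vanish identically. Thus $\mathcal L$ has a nontrivial kernel over the field $\mathbb C(t)$. Clearing denominators gives a nonzero polynomial $q(t,y)$ such that $q(t,\cdot)e^{it\Delta}v=0$ for all $t$.

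It follows that $e^{it\Delta}v$ vanishes on $I\times\Omega$ for some open interval $I$ and some ball $\Omega$. The characteristic hyperplanes of $i\partial_t+\Delta$ are $\{t=\text{const}\}$, so each one that meets $I\times\R^n$ also meets $I\times\Omega$. By Holmgren's theorem for convex sets \cite[Theorem 8.6.8]{Ho}, $e^{it\Delta}v$ vanishes on $I\times\R^n$. Hence $v=0$.
\end{proof}

\subsection{The compactness argument}
\begin{proof}[Proof of Proposition \ref{key}]
Fix a configuration $(t_j,p_j)_{j\le B}$. The sums $\sum_je^{-it_j\Delta}\psi_j$, with $\psi_j\in C_c^\infty(\{p_j\ne0\})$, are dense in $\cH^K$. Indeed, an element of $\cH^{-K}$ that annihilates them satisfies the hypothesis of Lemma \ref{uniq}, with $q_j$ a nonzero component of $p_j$. We may therefore choose the $\psi_j$ and $c_0>0$ so that
\[
\Big\|\phi-\sum_je^{-it_j\Delta}\psi_j\Big\|_K<\eta,\qquad |p_j|>c_0\ \text{ on }\supp\psi_j .
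\]
These conditions imply \eqref{keyest}. They persist, with the same $\psi_j$, for nearby configurations. The set of configurations is compact, so finitely many choices suffice.
\end{proof}

\section{Two lemmata on the damping}\label{s:lemmata}
From now until the end of Section \ref{s:main} we assume \eqref{H}. Functions on $\T^n$ are viewed as periodic functions on $\R^n$. We fix $\theta\in(0,1)$ and choose $N,\nu,K$, with $N,K$ integers, such that
\[
\tfrac\theta2(N+1)\ge1+\tfrac1\gamma,\qquad \nu=2\gamma(N+1),\qquad 2K\ge\nu+2n+1 .
\]
Let $\cP$ be the set of polynomial maps of degree at most $N$ with $\frac12\le\sup_{|y|\le1}|p(y)|\le2$, and let $B$ be given by Proposition \ref{key}. The parameter $\lambda$ is large, and $0<\tau\le\lambda^{-\theta}$. The constants $C,c>0$ never depend on $\lambda$, $\tau$, $u$ or the point of phase space.

We add a small positive constant to the damping by setting
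\[
\widetilde F=(F,\lambda^{-1/\gamma}),\qquad V=\lambda|\widetilde F|^{2\gamma},\qquad V_\tau(x)=\sup_{|y|\le1}V(x+\sqrt\tau y).
\]
Then $V$ is comparable to $\lambda b+\lambda^{-1}$, and $V_\tau$ is nondecreasing in $\tau$.

\subsection{Scaling}
\begin{lemma}\label{scaling}
For every $x$ there is $p_{\tau,x}\in\cP$ such that
\begin{equation}\label{taylor}
\Big|\Big(\frac{V(x+\sqrt\tau y)}{V_\tau(x)}\Big)^{\frac1{2\gamma}}-|p_{\tau,x}(y)|\Big|\le C\lambda^{-1}|y|^{N+1},\qquad y\in\R^n .
\end{equation}
Moreover, for all $\tau'\ge\tau$ and all $x,x'\in\R^n$,
\begin{equation}\label{temp}
V_{\tau'}(x')\le C\Big(\frac{\tau'}\tau\Big)^{\nu/2}\Big(1+\frac{|x-x'|}{\sqrt\tau}\Big)^\nu V_\tau(x).
\end{equation}
\end{lemma}
\begin{proof}
Divide the map $y\mapsto\widetilde F(x+\sqrt\tau y)$ by the supremum of its norm on the unit ball, which is at least $\lambda^{-1/\gamma}$. Let $p_{\tau,x}$ be the Taylor polynomial of degree $N$ of the quotient. The remainder is at most $C\lambda^{1/\gamma}\tau^{(N+1)/2}|y|^{N+1}\le C\lambda^{-1}|y|^{N+1}$. This gives \eqref{taylor}, and shows that $p_{\tau,x}\in\cP$ for large $\lambda$. In particular $V(x+\sqrt\tau y)\le C(1+|y|)^\nu V_\tau(x)$ for all $y$, which implies \eqref{temp}.
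\end{proof}

\subsection{Recurrence}
Fix $\eps>0$ and set
\[
Q=1\ \text{ if $F$ is analytic},\qquad Q=\lceil\lambda^\eps\rceil^n\ \text{ otherwise}.
\]
\begin{lemma}\label{rec}
There are an integer $J\ge1$ and a constant $C$ with the following property. For every $y\in\R^n$ there is $l\in\{1,\dots,Q\}$ such that
\[
V_\tau(x)\le C\max_{1\le j\le J}V_\tau(x+jly)\qquad\text{for all $x$ and $\tau$}.
\]
\end{lemma}
\begin{proof}
It suffices to prove the inequality with $|\widetilde F|$ in place of $V_\tau$.

Suppose that $F$ is analytic. The ring of real-analytic functions on the compact manifold $\T^n\times\T^n$ is Noetherian \cite{Fr}. Hence, for some $J\geq1$, the components of $F(x+Jy)$ lie in the ideal generated by those of $F(x+jy)$, $0\le j<J$. Thus $|F(x+Jy)|\le C\max_{0\le j<J}|F(x+jy)|$ for all $x,y$. Replacing $(x,y)$ by $(x+Jy,-y)$ gives the claim with $l=1$.

In general, take $J\ge1/(\gamma\eps)$. By the pigeonhole principle there is $1\le l\le Q$ such that $ly\equiv e$ modulo $2\pi\Z^n$, with $|e|\le C\lambda^{-\eps}$. The finite difference of order $J$ satisfies
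\[
\Big|\sum_{j=0}^J(-1)^j\binom JjF(x+je)\Big|\le C|e|^J\le C\lambda^{-1/\gamma}.
\]
Since $|\widetilde F|\ge\lambda^{-1/\gamma}$ everywhere, the claim follows.
\end{proof}

For $z=(x,\xi)$ we write $\Phi_tz=(x+2t\xi,\xi)$ and $V_\tau(z)=V_\tau(x)$. The damping met by a tube of duration $\tau$ and radius $\sqrt\tau$ is measured by
\[
w_\tau(z)=\tau\sup_{|t|\le\tau}V_\tau(\Phi_tz),\qquad I_\tau(z,t)=\Big|\int_0^tV_\tau(\Phi_sz)\,ds\Big| .
\]
Note that $I_\tau(z,t)\le w_\tau(z)$ for $|t|\le\tau$. With $\kappa=1/(JQ)$, Lemma \ref{rec} implies
\begin{equation}\label{wprop}
w_\tau\le w_{(1+\kappa)\tau}\le Cw_\tau,\qquad w_\tau(z)\le CQ^2\int_{-\tau}^\tau V_\tau(\Phi_tz)\,dt .
\end{equation}
To see this, take $y=-2s\xi$ in the lemma, which gives
\[
V_\tau(\Phi_tz)\le C\max_{1\le i\le JQ}V_\tau(\Phi_{t-is}z)\qquad\text{for all }t,s .
\]
If $\tau<t\le(1+\kappa)\tau$ and $s=\kappa\tau$, all the times $t-is$ lie in $[0,\tau]$. Together with \eqref{temp}, this proves the first part of \eqref{wprop}. If $0\le t\le\tau$, bound the maximum by the sum and average over $s\in[0,\kappa\tau]$. This proves the second part. Negative $t$ are treated symmetrically.

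\section{Estimates on wave packets}\label{s:packets}
Let $u\in H^2(\T^n)$ and $f=P_\lambda u$. All our bounds are expressed through
\[
\cE_\tau=\tau\int_{\T^n}V|u|^2\,dx+\tau^2\|f\|^2 .
\]
Since $\lambda\int b|u|^2=\operatorname{Im}\la f,u\ra$, we have $\cE_\tau\le C(\tau\|f\|\|u\|+\lambda^{-1}\|u\|^2+\tau^2\|f\|^2)$. Therefore, for large $\lambda$,
\begin{equation}\label{absorb}
\|u\|^2\le A\,\cE_\tau\ \text{ with }1\le A\le C\lambda^{1/2}\quad\Longrightarrow\quad\|u\|\le CA\tau\|f\| .
\end{equation}

\subsection{The wave packet transform}
Let $X=\T^n\times\R^n$, with the measure $dz=(2\pi)^{-n}dx\,d\xi$, which is preserved by $\Phi_t$. Set
\[
\Pi_{\tau,z}\psi(y)=\tau^{-n/4}e^{i\xi\cdot(y-x)}\psi\Big(\frac{y-x}{\sqrt\tau}\Big),\qquad
\la z\ra_\tau=\big(1+\tau^{-1}|x|^2+\tau|\xi|^2\big)^{1/2}.
\]
For $v\in L^2(\T^n)$ we define two functions on $X$, the pairing being taken on $\R^n$:
\[
T_\tau v(z)=\la v,\Pi_{\tau,z}\phi\ra,\qquad
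v_\tau^*(z)=\|\Pi_{\tau,z}^{-1}v\|_{-K}=\Big(\int_{\R^{2n}}\la z-z'\ra_\tau^{-2K}|T_\tau v(z')|^2dz'\Big)^{1/2}.
\]
Clearly $|T_\tau v|\le Cv_\tau^*$. Plancherel's formula in $\xi$ reads
\begin{equation}\label{planch}
(2\pi)^{-n}\int|\la v,\Pi_{\tau,z}\psi\ra|^2d\xi=\int|v(x+\sqrt\tau y)|^2|\psi(y)|^2dy .
\end{equation}
In particular $\int_X|T_\tau v|^2dz=\|v\|^2$.

We call a positive function $a$ on $X$ \emph{admissible} if $a(z)\le C\la z-z'\ra_\tau^\nu a(z')$ for all $z,z'\in\R^{2n}$. By \eqref{temp}, the functions $V_\tau\circ\Phi_t$ with $|t|\le\tau$ are uniformly admissible. Admissibility is preserved under inverses, suprema and infima, so $w_\tau$ is admissible too. Since $2K\ge\nu+2n+1$, every admissible $a$ satisfies
\begin{equation}\label{weight}
\int_Xa\,(v_\tau^*)^2dz\le C\int_Xa\,|T_\tau v|^2dz .
\end{equation}
If $a$ depends only on $x$, then by \eqref{planch} the right side is at most $C\int_{\T^n}a|v|^2dx$.

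We shall use the Galilean identity
\begin{equation}\label{galilei}
e^{it\Delta}\Pi_{\tau,z}=e^{it|\xi|^2}\,\Pi_{\tau,\Phi_tz}\,e^{i(t/\tau)\Delta}.
\end{equation}
The bounds on $e^{it\Delta}$ and on dilations recalled in the appendix give, for $|t|\le\tau$ and any $\tau'>0$,
\begin{equation}\label{change}
c\,v_\tau^*(z)\le(e^{it\Delta}v)_\tau^*(\Phi_tz)\le Cv_\tau^*(z),\qquad
(v_\tau^*)^2\le C\max\Big(\frac\tau{\tau'},\frac{\tau'}\tau\Big)^K(v_{\tau'}^*)^2 .
\end{equation}

\subsection{Propagation}
Let $U(t)=e^{it(\Delta+\lambda^2)}$.
\begin{lemma}\label{prop}
There is a function $G_\tau\ge0$ on $X$, with $\int_XG_\tau\,dz\le C\cE_\tau$, such that for all $z$ and $|t|\le\tau$,
\begin{align}
(U(t)u-u)_\tau^*(\Phi_tz)^2&\le C\big(1+I_\tau(z,t)\big)G_\tau(z),\label{displ}\\
u_\tau^*(z)^2&\le Cu_\tau^*(\Phi_tz)^2+C\big(1+I_\tau(z,t)\big)G_\tau(z).\label{transport}
\end{align}
\end{lemma}
\begin{proof}
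Set
\[
G_\tau(z)=\int_{-\tau}^\tau\Big[V_\tau^{-1}\big((\lambda bu)_\tau^*\big)^2+\tau(f_\tau^*)^2\Big](\Phi_sz)\,ds .
\]
The integral bound follows from \eqref{weight}, with $a=1/V_\tau$ and $a=1$, because $(\lambda b)^2/V_\tau\le CV$. Next,
\[
U(t)u-u=-i\int_0^tU(t-s)(f-i\lambda bu)\,ds .
\]
By \eqref{change}, this yields
\[
(U(t)u-u)_\tau^*(\Phi_tz)\le C\Big|\int_0^t\big[f_\tau^*+(\lambda bu)_\tau^*\big](\Phi_sz)\,ds\Big| .
\]
The Cauchy--Schwarz inequality gives \eqref{displ}. Inequality \eqref{transport} follows from \eqref{displ} and \eqref{change}.
\end{proof}

\subsection{Observation}
\begin{lemma}\label{obs}
Let $\eta,\delta>0$. For large $\lambda$ there is a function $O_\tau\ge0$ on $X$, with $\tau\int_XV_\tau O_\tau\,dz\le C\cE_\tau$, such that
\[
|T_\tau u(z)|^2\le\eta\,u_\tau^*(z)^2+C\sum_{j=1}^BO_\tau(\Phi_{t_j}z)+C\big(1+\max_jI_\tau(z,t_j)\big)G_\tau(z)
\]
for all $z$ and all $t_1,\dots,t_B\in[-\tau,\tau]$ at mutual distances at least $\delta\tau$. Here $C$ depends on $\eta$ and $\delta$.
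\end{lemma}
\begin{proof}
Take $c_0$ and $\Psi$ from Proposition \ref{key}, with $\sqrt{\eta/2}$ in place of $\eta$. Let $\Psi_{\tau,x}$ consist of those $\psi\in\Psi$ for which $V(x+\sqrt\tau y)\ge(c_0/2)^{2\gamma}V_\tau(x)$ whenever $y\in\supp\psi$. Set
\[
O_\tau(z)=\sum_{\psi\in\Psi_{\tau,x}}|\la u,\Pi_{\tau,z}\psi\ra|^2 .
\]
The integral bound follows from \eqref{planch}.

Given $z$, let $x_j=x+2t_j\xi$. Apply Proposition \ref{key} to $v=\Pi_{\tau,z}^{-1}u$, with the times $t_j/\tau$ and the polynomials $p_{\tau,x_j}$. For large $\lambda$, \eqref{taylor} shows that $\psi_j\in\Psi_{\tau,x_j}$. By \eqref{galilei},
\[
|\la e^{i(t_j/\tau)\Delta}v,\psi_j\ra|=|\la U(t_j)u,\Pi_{\tau,\Phi_{t_j}z}\psi_j\ra|
\le O_\tau(\Phi_{t_j}z)^{1/2}+C(U(t_j)u-u)_\tau^*(\Phi_{t_j}z).
\]
We square \eqref{keyest} and use \eqref{displ}.
\end{proof}

\section{Proof of Theorem \ref{lip}: the Lipschitz case}\label{s:lip}
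In this section $1\le m<\infty$, and we take
\begin{equation}\label{top}
\theta=\frac1{m\gamma+1},\qquad\tau=\lambda^{-\theta},\qquad\text{so that}\quad\lambda\tau^{m\gamma}=\frac1\tau .
\end{equation}
The next lemma does not use the Lipschitz condition and will be needed again.

\begin{lemma}\label{floor}
Fix $\delta>0$. For large $\lambda$, every $z$ with $|\xi|\ge\lambda/2$ and every interval $\mathcal I$ of length $\delta\tau$ satisfy $\int_{\mathcal I}V_\tau(\Phi_tz)\,dt\ge c\delta$. Moreover, as $\lambda\to\infty$,
\begin{equation}\label{low}
\int_{|\xi|\le\lambda/2}|T_\tau u|^2dz\le C\cE_\tau+o(1)\|u\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{m}, every geodesic meets the set where $S=\sum_{|\alpha|\le m}|\partial^\alpha F|$ is positive. By compactness of $S^*\T^n$ and uniform continuity of $S$, there are $L,c>0$ such that every geodesic segment of length $L$ contains a segment of length $c$ on which $S\ge c$. At a point $x$ where $S(x)\ge c$, Taylor's formula and the equivalence of norms on polynomials give
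\[
\sup_{|y|\le1}|F(x+ry)|\ge c'r^m-Cr^{m+1}\qquad(0<r\le1).
\]
Hence $V_\tau(x)\ge c''\lambda\tau^{m\gamma}=c''/\tau$. For $t\in\mathcal I$, the point $x+2t\xi$ covers a length at least $\delta\tau\lambda$, which tends to infinity. This proves the first assertion.

Let $u'$ be the part of $u$ with Fourier modes $|k|\le3\lambda/4$, and let $u''=u-u'$. The equation gives $\|u'\|\le C\lambda^{-2}\|f\|+C\lambda^{-1}\|u\|$. The Fourier modes remain orthogonal in $x$ after applying $T_\tau$, so
\[
\int_{|\xi|\le\lambda/2}|T_\tau u''|^2dz\le\|u''\|^2\int_{|\zeta|\ge\sqrt\tau\lambda/4}\phi(\zeta)^2d\zeta=o(1)\|u\|^2 .
\]
This proves \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
Let $\Lambda\ge1$, and split $X$ according to the size of $I_\tau(z,\tau)$.

\smallskip\noindent\textbf{The strongly damped region.}
Since $|F|^{1/m}$ is Lipschitz, \eqref{top} gives $V_\tau\le C(V+1/\tau)$. By \eqref{weight},
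\[
\tau\int_XV_\tau(u_\tau^*)^2dz\le C(\cE_\tau+\|u\|^2).
\]
If $I_\tau(z,\tau)\ge\Lambda$, choose $t_*\in(0,\tau]$ with $I_\tau(z,t_*)=\Lambda$. Average \eqref{transport} over $[0,t_*]$ against the probability measure $\Lambda^{-1}V_\tau(\Phi_tz)\,dt$. This gives
\[
u_\tau^*(z)^2\le\frac C\Lambda\int_0^\tau\big[V_\tau(u_\tau^*)^2\big](\Phi_tz)\,dt+C\Lambda G_\tau(z).
\]
The integral of $|T_\tau u|^2$ over this region is thus at most $C\Lambda^{-1}\|u\|^2+C\Lambda\cE_\tau$.

\smallskip\noindent\textbf{The weakly damped region.}
Suppose that $I_\tau(z,\tau)<\Lambda$ and $|\xi|\ge\lambda/2$. Let $\mathcal I_j=[\frac{2j-1}{2B}\tau,\frac jB\tau]$ for $1\le j\le B$. By Lemma \ref{floor}, there are $t_j\in\mathcal I_j$ such that
\[
O_\tau(\Phi_{t_j}z)\le C\int_0^\tau[V_\tau O_\tau](\Phi_tz)\,dt .
\]
We apply Lemma \ref{obs} with $\delta=1/(2B)$ and integrate. The integral of $|T_\tau u|^2$ over this region is at most $C\eta\|u\|^2+C_{\eta,\Lambda}\cE_\tau$.

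\smallskip\noindent\textbf{Conclusion.}
Add these two bounds to \eqref{low}, and take $\Lambda$ large and $\eta$ small. We obtain $\|u\|^2\le C\cE_\tau$. By \eqref{absorb}, $\|u\|\le C\tau\|f\|$. This is \eqref{res} with $\alpha=\frac{m\gamma}{m\gamma+1}$, and Proposition \ref{BT} applies.
\end{proof}

\section{Proof of Theorem \ref{main}: the general case}\label{s:main}
We return to an arbitrary $\theta\in(0,1)$ and $0<\tau\le\lambda^{-\theta}$. Set
\[
h_\tau=\frac{w_\tau}{1+w_\tau},\qquad \tilde h_\tau=\frac{w_\tau}{(1+w_\tau)^2},\qquad A_\tau=\int_Xh_\tau|T_\tau u|^2dz .
\]
The weight $h_\tau$ selects the tubes with $w_\tau\gtrsim1$. The weight $\tilde h_\tau$ selects the \emph{critical} tubes, for which $w_\tau$ is of order one.

\begin{proposition}\label{A}
Let $\sigma=2K+\nu+6$. For large $\lambda$ and all $0<\tau\le\lambda^{-\theta}$, we have $A_\tau\le CQ^\sigma\cE_\tau$.
\end{proposition}

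Note that $\sigma$ depends on $n,\gamma,\theta$, but not on the number $\eps$ used to define $Q$.

\subsection{The critical region}
We first prove
\begin{equation}\label{crit}
\int_X\tilde h_\tau(u_\tau^*)^2dz\le CQ^{\sigma-1}\cE_\tau .
\end{equation}

\noindent\textbf{Tubes damped at $B$ separated times.}
Let $\beta_\tau(z)$ be the $B$-th largest of the $BJ$ numbers $\tau V_\tau(\Phi_{j\tau/(BJ)}z)$, $1\le j\le BJ$. Set $a_\tau=\min(\beta_\tau,1/w_\tau)$. This weight is admissible. Since $\beta_\tau\le w_\tau$, it satisfies $a_\tau(1+w_\tau)\le2$.

For each $z$, apply Lemma \ref{obs} with $\delta=1/(BJ)$ and with the $B$ times that give the largest values. At these times $a_\tau(z)\le\tau V_\tau(\Phi_{t_j}z)$. Hence
\[
a_\tau|T_\tau u|^2\le\eta\,a_\tau(u_\tau^*)^2+C\tau\sum_{j=1}^{BJ}[V_\tau O_\tau]\circ\Phi_{j\tau/(BJ)}+CG_\tau .
\]
We integrate over $X$ and use \eqref{weight}, whose constant does not depend on $\eta$. For small $\eta$ the first term is absorbed, and we find
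\begin{equation}\label{step1}
\int_Xa_\tau(u_\tau^*)^2dz\le C\cE_\tau\qquad\text{for all }0<\tau\le\lambda^{-\theta}.
\end{equation}

\noindent\textbf{Tubes damped at one time.}
We claim that, for $|t|\le\tau$,
\begin{equation}\label{step2}
\int_X\min\Big(\tau V_\tau(\Phi_tz),\frac1{w_\tau(z)}\Big)u_\tau^*(\Phi_tz)^2dz\le CQ^{\sigma-3}\cE_\tau .
\end{equation}
Let $s_l=l\kappa\tau/Q$ for $1\le l\le Q$, so that $\tau/(JQ^2)\le s_l\le\kappa\tau$. Fix $z$ and write $z'=\Phi_tz$. Apply Lemma \ref{rec} with $y=2s_1\xi/(BJ)$, and put $s=s_l$ for the resulting $l$. The numbers $v_j=V_s(\Phi_{js/(BJ)}z')$ then satisfy
\[
v_i\le C\max_{i<j\le i+J}v_j\qquad(i\ge0).
\]
Iterating, we find indices $1\le j_1<\dots<j_B\le BJ$ with $v_{j_i}\ge c\,v_0$. Together with \eqref{temp}, this gives
\[
\beta_s(z')\ge c\,sV_s(z')\ge c\,(s/\tau)^{1+\nu/2}\,\tau V_\tau(z').
\]
Since $|t|+s\le(1+\kappa)\tau$, \eqref{wprop} gives $w_s(z')\le Cw_\tau(z)$. By \eqref{change}, $u_\tau^*(z')^2\le C(\tau/s)^Ku_s^*(z')^2$. The integrand in \eqref{step2} is therefore at most
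\[
CQ^{2K+\nu+2}\sum_{l=1}^Q\big[a_{s_l}(u_{s_l}^*)^2\big](\Phi_tz).
\]
Now \eqref{step2} follows from \eqref{step1} at the scales $s_l$, since $\cE_{s_l}\le\cE_\tau$.

\smallskip\noindent\textbf{Averaging along the tube.}
The second part of \eqref{wprop} and \eqref{transport} give
\[
\tilde h_\tau(z)u_\tau^*(z)^2\le\frac{CQ^2}\tau\int_{-\tau}^\tau\frac{\tau V_\tau(\Phi_tz)}{(1+w_\tau(z))^2}\,u_\tau^*(\Phi_tz)^2dt+CQ^2G_\tau(z).
\]
As $\tau V_\tau(\Phi_tz)\le w_\tau(z)$, the fraction under the integral is bounded by the minimum in \eqref{step2}. Integrating over $X$ proves \eqref{crit}.

\subsection{Summation over the scales}
Let $\tau'=\tau/(1+\kappa)$. We show that
\begin{equation}\label{tele}
|A_\tau-A_{\tau'}|\le C\int_X\tilde h_\tau(u_\tau^*)^2dz .
\end{equation}
Let $\mathcal K(z,z')=\la\Pi_{\tau',z'}\phi,\Pi_{\tau,z}\phi\ra$. Since $\tau/2\le\tau'\le\tau$, this Gaussian kernel decays faster than any power of $\la z-z'\ra_\tau$. The inversion formula gives
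\[
T_\tau u(z)=\int_{\R^{2n}}\mathcal K(z,z')T_{\tau'}u(z')\,dz',\qquad
T_{\tau'}u(z')=\int_{\R^{2n}}\overline{\mathcal K(z,z')}\,T_\tau u(z)\,dz .
\]
Insert the first identity in $A_\tau$ and the second in $A_{\tau'}$. The integrands are invariant under simultaneous translation of $x$ and $x'$ by $2\pi\Z^n$, so either variable may be the one restricted to $X$. Hence
\[
A_\tau-A_{\tau'}=\int_X\int_{\R^{2n}}\big(h_\tau(z)-h_{\tau'}(z')\big)\mathcal K(z,z')\,T_{\tau'}u(z')\,\overline{T_\tau u(z)}\,dz'\,dz .
\]
By \eqref{wprop} and admissibility, the ratio $w_{\tau'}(z')/w_\tau(z)$ and its inverse are at most $C\la z-z'\ra_\tau^\nu$. Therefore
\[
|h_\tau(z)-h_{\tau'}(z')|=\frac{|w_\tau(z)-w_{\tau'}(z')|}{(1+w_\tau(z))(1+w_{\tau'}(z'))}\le C\la z-z'\ra_\tau^{2\nu}\,\tilde h_\tau(z).
\]
By the Cauchy--Schwarz inequality, the inner integral is at most $C\tilde h_\tau(z)u_{\tau'}^*(z)|T_\tau u(z)|$. With \eqref{change}, this proves \eqref{tele}.

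\begin{proof}[Proof of Proposition \ref{A}]
Let $\tau_i=(1+\kappa)^{-i}\tau$. For fixed $\lambda$ we have $A_{\tau_i}\le\tau_i\|V\|_{L^\infty}\|u\|^2\to0$. Also $\cE_{\tau_i}\le(1+\kappa)^{-i}\cE_\tau$. By \eqref{tele} and \eqref{crit},
\[
A_\tau\le CQ^{\sigma-1}\sum_{i\ge0}\cE_{\tau_i}\le C\kappa^{-1}Q^{\sigma-1}\cE_\tau\le CQ^\sigma\cE_\tau .\qedhere
\]
\end{proof}

\subsection{End of the proof}
\noindent\textbf{Finite order.}
Suppose that $m<\infty$. This is the case when $F$ is analytic, since $\ord_xF$ is then finite and upper semicontinuous on $\T^n$. Take $\theta$ and $\tau$ as in \eqref{top}. By Lemma \ref{floor}, $h_\tau\ge c$ for $|\xi|\ge\lambda/2$. Proposition \ref{A} and \eqref{low} then give $\|u\|^2\le CQ^\sigma\cE_\tau$. For small $\eps$, \eqref{absorb} yields
\[
\lambda^{\frac1{m\gamma+1}}\|u\|\le CQ^\sigma\|P_\lambda u\| .
\]
If $F$ is analytic, then $Q=1$, and Proposition \ref{BT} gives (ii). Otherwise $Q^\sigma\le C\lambda^{n\sigma\eps}$ with $\eps$ arbitrarily small, which gives (i).

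\smallskip\noindent\textbf{Infinite order.}
Let $\theta$ be small and $\tau=\lambda^{-\theta}$. For $0\le t\le\tau$ we have
\[
\|U(t)u-u\|^2=\int_X|T_\tau(U(t)u-u)(\Phi_tz)|^2dz .
\]
Where $I_\tau(z,t)\le1$, the integrand is at most $CG_\tau(z)$ by \eqref{displ}. Elsewhere $w_\tau\ge1$ at both $z$ and $\Phi_tz$. There, by \eqref{change}, the integrand is at most
\[
C[h_\tau(u_\tau^*)^2](z)+C[h_\tau(u_\tau^*)^2](\Phi_tz).
\]
The weight $h_\tau$ is admissible, so \eqref{weight} and Proposition \ref{A} give $\|U(t)u-u\|^2\le CQ^\sigma\cE_\tau$. Since $U$ is a unitary group,
\[
\|U(t)u-u\|^2\le C\tau^{-2}Q^\sigma\cE_\tau\qquad(0\le t\le1).
\]

We now use the observability of the Schr\"odinger group on the torus \cite{Ja,Ko,AM}. It states that, for every nonempty open $\omega\subset\T^n$,
\[
\|v\|^2\le C_\omega\int_0^1\|e^{it\Delta}v\|_{L^2(\omega)}^2dt,\qquad v\in L^2(\T^n).
\]
Choose $\omega$ on which $|F|\ge c$. Then $\|u\|_{L^2(\omega)}^2\le C\tau^{-1}\cE_\tau$, and we obtain $\|u\|^2\le C\tau^{-2}Q^\sigma\cE_\tau$. For small $\theta$ and $\eps$, \eqref{absorb} gives
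\[
\|u\|\le C\lambda^{\theta+n\sigma\eps}\|P_\lambda u\| .
\]
Choosing first $\theta$ and then $\eps$, we get \eqref{res} for every $\alpha>1$. This completes the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{local}: from tori to manifolds}\label{s:local}
\subsection{A geometric control estimate}
The set $Z$ is compact, being the projection of a closed subset of $S^*M$. Put
\[
\cR(u)=\|b^{1/2}u\|+\lambda^{-1}\|P_\lambda u\|+\lambda^{-2}\|u\| .
\]
\begin{lemma}\label{gcc}
If $\psi\in C^\infty(M)$ vanishes near $Z$, then $\|\psi u\|+\lambda^{-1}\|\psi\nabla u\|\le C\cR(u)$ for large $\lambda$. The same holds with $P_\lambda^*$ in place of $P_\lambda$.
\end{lemma}
\begin{proof}
By compactness, all geodesics issued from $\supp\psi$ meet, in bounded time, one open set $\omega$ on which $b\ge c$. Apply the semiclassical elliptic and propagation estimates \cite[Theorems E.33 and E.47]{DZ} to the selfadjoint operator $-\lambda^{-2}\Delta_g-1$. They give
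\[
\|\psi u\|+\lambda^{-1}\|\psi\nabla u\|\le C\|u\|_{L^2(\omega)}+C\lambda^{-1}\|(\Delta_g+\lambda^2)u\|+C\lambda^{-2}\|u\| .
\]
It remains to note that $\|(\Delta_g+\lambda^2)u\|\le\|P_\lambda u\|+C\lambda\|b^{1/2}u\|$.
\end{proof}

\subsection{Transfer of the estimate}
Assume \eqref{res} for the operator $P_\lambda'$ on $M'$, and write $\mu=\lambda^{1-\alpha}\in[\lambda^{-1},\lambda]$. Identify the two neighbourhoods. Let $\chi$ be a cutoff supported in them and equal to $1$ near $Z\cup Z'$. Let $u\in H^2(M)$ and $f=P_\lambda u$.

The operator $P_\lambda'$ is injective and Fredholm of index zero. We can therefore solve $(P_\lambda')^*v=\chi u$ on $M'$, with $\|v\|\le C\mu^{-1}\|\chi u\|$. Let $\cR'(v)$ be the analogue of $\cR$ for $(P_\lambda')^*$. Since $\lambda\int b'|v|^2\le\|\chi u\|\|v\|$, we have $\lambda\cR'(v)^2\le C\mu^{-1}\|\chi u\|^2$. Now
\[
\|\chi u\|^2=\la P_\lambda'\chi u,v\ra=\la\chi f,v\ra-\la[\Delta_g,\chi]u,v\ra+i\lambda\la(b'-b)\chi u,v\ra .
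\]
The last two terms are at most $C\lambda\cR(u)\cR'(v)$, by Lemma \ref{gcc} on both manifolds and by the comparability of $b$ and $b'$. Hence
\[
\|\chi u\|\le C\mu^{-1}\|f\|+C(\lambda/\mu)^{1/2}\cR(u).
\]
Lemma \ref{gcc} also gives $\|(1-\chi)u\|\le C\cR(u)$. Using $\lambda\int b|u|^2\le\|f\|\|u\|$, we conclude that
\[
\|u\|^2\le C\mu^{-2}\|f\|^2+C\mu^{-1}\|f\|\|u\|+C\lambda^{-2}\|u\|^2 .
\]
This is \eqref{res} on $M$ for large $\lambda$. The converse follows by symmetry.\qed

\section{Proof of Theorem \ref{lower}: the lower bound}\label{s:lower}
The closed set $\{x:\ord_xF\ge\ell\}$ contains a geodesic, and hence its closure, which is a translate of a subtorus of positive dimension. It therefore contains a closed geodesic $\Gamma=x_0+\R k$ with $k\in\Z^n\setminus\{0\}$. By Taylor's formula, $b\le C\dist(x,\Gamma)^{2\ell\gamma}$.

Let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$. Set
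\[
\lambda_j=j|k|,\qquad r=\lambda_j^{-\frac1{2\ell\gamma+2}},\qquad u_j(x)=c_j\,e^{ijk\cdot x}\chi\big(\dist(x,\Gamma)/r\big),
\]
with $c_j$ chosen so that $\|u_j\|=1$. For large $j$ the cutoff is smooth, and it is constant in the direction $k$. Thus
\[
\|P_{\lambda_j}u_j\|\le C\big(r^{-2}+\lambda_jr^{2\ell\gamma}\big)\le C\lambda_j^{1-\alpha},\qquad\alpha=\frac{\ell\gamma}{\ell\gamma+1}.
\]

The function $e^{i\lambda_jt}u_j$ has energy at least $\lambda_j^2/2$, and it solves the damped wave equation with source $e^{i\lambda_jt}P_{\lambda_j}u_j$. By Duhamel's formula, the solution of \eqref{wave} with data $(u_j,i\lambda_ju_j)$ satisfies $E^{1/2}\ge\lambda_j/2$ at time $c\lambda_j^\alpha$, for a small constant $c$. These data have norm $O(\lambda_j^2)$ in $H^2\times H^1$. Any decay rate therefore obeys $\rho(c\lambda_j^\alpha)\ge c'/\lambda_j$, which excludes $\rho(t)=o(t^{-1/\alpha})$.\qed

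\section{Comments on the method}\label{s:comments}
The scale \eqref{top} is the one found in \cite{LL} when $m=1$. For general $F$ a single scale is not enough, because the order of vanishing varies along the zero set. A packet is estimated instead at the scale where $w_\tau$ is of order one. At that scale the damping is strong enough to observe it and weak enough to be treated as a source term. No commutator with $b$ and no cutoff adapted to $b$ is needed. The construction of such a cutoff is the step that confines the argument of \cite{AL} to dimension two.

Several of the ideas come from elsewhere. The choice of scale by a stopping rule is in the spirit of the Fefferman--Phong decompositions \cite{Fe}. Deriving a uniform inequality from a uniqueness statement and compactness under translations is Beurling's method of weak limits, used in time-frequency analysis in \cite{GOR}. Schr\"odinger observability was applied to damped waves in \cite{AL}. Theorem \ref{local} is a gluing argument of a familiar kind \cite{DV,BZ1}.

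The loss in Theorem \ref{main}(i) for finite $m$ comes only from the factor $Q$ in Lemma \ref{rec}. A smooth, non-analytic damping can act on a tube during a few very short intervals of time, and we control this concentration only up to a factor $\lambda^\eps$. Whether the rate $t^{-1-1/(m\gamma)}$ holds for every smooth $F$ with $2\le m<\infty$ remains open.

\appendix
\section{Shubin--Sobolev spaces}
For $s\in\Z$, the space $\cH^s$ consists of the tempered distributions $v$ on $\R^n$ for which
\[
\|v\|_s^2=\int_{\R^{2n}}\la z\ra_1^{2s}\,|\la v,\Pi_{1,z}\phi\ra|^2dz<\infty .
\]
We use the following standard facts; see \cite[\S25]{Sh}, \cite[Chapter 11]{Gr} and \cite{BCG}.
\begin{itemize}
\item For $v\in\mathcal S'$ and $\psi\in\mathcal S$, the inversion formula reads
$\la v,\psi\ra=\int\la v,\Pi_{\tau,z}\phi\ra\la\Pi_{\tau,z}\phi,\psi\ra\,dz$.
\item The Schwartz space is dense in each $\cH^s$. The space $\cH^{-K}$ is the dual of $\cH^K$, and $|\la v,\psi\ra|\le\|v\|_{-K}\|\psi\|_K$.
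\item For $K\ge0$, the norm $\|v\|_K$ is equivalent to $\sum_{|\alpha|+|\beta|\le K}\|y^\alpha\partial^\beta v\|$.
\end{itemize}
It follows that elements of $\cH^{-K}$ are distributions of order at most $K$. Since $e^{-it\Delta}ye^{it\Delta}=y+2tD$, the group $e^{it\Delta}$ is strongly continuous on $\cH^{\pm K}$, and uniformly bounded there for $|t|\le1$. Finally, the unitary dilation by a factor $r$ has norm at most $C\max(r,1/r)^K$ on $\cH^{\pm K}$.

\end{document}
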